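\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{mainrmk}{\sc Remark}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Yl}{Y_{\mathrm{lin}}}
\newcommand{\Yc}{Y_{\mathrm{cub}}}

\title{A Bach-flat metric on the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $\Sp^4$ carries a Bach-flat metric which is not conformally flat. The metric has cohomogeneity one, descends to $\mathbb{RP}^4$, and has Weyl energy between $16\pi^2$ and $18\pi^2$.
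\end{abstract}
\maketitle

\section{Introduction}
A metric $g$ on a closed four-manifold is \emph{Bach-flat} if it is a critical point of the Weyl functional $\mathcal W(g)=\int|W|^2$, where $W$ is viewed as an operator on $\Lambda^2$. The Euler--Lagrange equation
\[
\nabla^k\nabla^lW_{ikjl}+\tfrac12R^{kl}W_{ikjl}=0
\]
is conformally invariant and of fourth order. Its classical solutions are the conformally Einstein metrics and the half conformally flat metrics \cite{Besse,LeBrun17}. On $\Sp^4$, the second class contains only conformally round metrics, and no other member of the first class is known. This leaves a basic question: is the round conformal class the only critical point of $\mathcal W$ on $\Sp^4$?

Earlier results give uniqueness when the Yamabe constant is positive and $\mathcal W$ is small \cite{CGY,CQY,Zhang}. In the direction of existence, Gursky and Viaclovsky \cite{GV} obtained critical metrics of modified functionals by gluing, and Malchiodi and Malizia \cite{MM} studied the Weyl energy of connected sums. The corresponding question for Yang--Mills connections on $\Sp^4$ was settled with the help of symmetry: non-minimal solutions were found in \cite{SSU,SS,Parker}.

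We also impose symmetry. The group $\SO(3)$ acts on $\Sp^4$ with cohomogeneity one, and the antipodal map generates a commuting $\mathbb Z_2$. Invariant self-dual metrics were studied in \cite{Tod,Hitchin}, and Einstein metrics of cohomogeneity one on closed four-manifolds were classified in \cite{Broder}. Our main result shows that the Bach equation has a solution which neither theory produces.

\begin{mainthm}\label{A}
There is a smooth $\SO(3)\times\mathbb Z_2$-invariant Bach-flat metric $g$ on $\Sp^4$ with $16\pi^2\le\mathcal W(g)<18\pi^2$. It is not conformally flat, not half conformally flat, and not conformal to an Einstein metric.
\end{mainthm}

\begin{mainrmk}
The number $16\pi^2$ is the energy of two copies of the Atiyah--Hitchin manifold \cite{AH} joined at infinity. The number $18\pi^2$ is the energy of two copies of a $\mathbb Z_2$-quotient of LeBrun's metric on $\mathcal O(-4)$ \cite{LeBrun88}. We do not decide whether $g$ becomes conformally Einstein after a hypersurface is removed.
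\end{mainrmk}

To our knowledge, this is the first Bach-flat metric on $\Sp^4$ that is not conformally round. Our cohomogeneity one setting follows the work of Buttsworth and Krishnan \cite{BK} on prescribed Ricci curvature. They use a reflection to work on half of the orbit space, and continue solutions topologically until they degenerate. Sign conditions preserved by the ODEs control the degeneration, and smoothness at the singular orbit turns out to be automatic. Our proof also uses a reflection, sign conditions and automatic smoothness, but finds the solution by a mountain pass argument rather than the Leray--Schauder degree.

Below the level $18\pi^2$, the only possible degeneration is the collapse of one circle direction, which we call a \emph{cusp}. We join a metric of low energy to a cusp without reaching that level. The main difficulty is to show that the energy can always be lowered while moving towards a cusp, and this is where the sign conditions enter. Smoothness is provided by our second result, whose notation is explained in Section \ref{Prelim}.

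\begin{mainthm}\label{B}
Let $g=d\tau^2/F+F\sigma_1^2+e^u\sigma_2^2+e^{-u}\sigma_3^2$ be Bach-flat for $0<\tau\le\tau_0$, and put $h=2\sinh(u/2)/\sqrt F$. Suppose that $F\in H^2$, $F(0)=0$, $F'(0)=4$, and
\begin{equation}\label{norm}
\int\big(h^2+\tau h'^2+\tau^3h''^2\big)\,d\tau<\infty .
\end{equation}
Then $g$ extends smoothly to the singular orbit at $\tau=0$.
\end{mainthm}

Section \ref{Prelim} sets up the variational problem, and Section \ref{Reg} proves Theorem \ref{B}. Section \ref{Bounds} gives the \emph{a priori} bounds, and Section \ref{Path} constructs the path to the cusp. Section \ref{Cusp} treats the equation near a cusp. Theorem \ref{A} is proved in Section \ref{Final}.

\section{Preliminaries}\label{Prelim}
In this section we compute the Weyl tensor of an invariant metric, choose a space of such metrics, and write the Bach equation as a first order system. Throughout, $(i,j,l)$ is a cyclic permutation of $(1,2,3)$, and $K$ denotes a constant that may change.

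\subsection{Invariant metrics}
View $\Sp^4$ as the unit sphere in the traceless symmetric $3\times3$ matrices, with $\SO(3)$ acting by conjugation. The principal orbits are $\Sp^3/Q_8$, and both singular orbits are $\mathbb{RP}^2$. Choose left-invariant forms with $d\sigma_i=\sigma_j\wedge\sigma_l$. Every invariant metric has the form
\[
g=ds^2+a_1^2\sigma_1^2+a_2^2\sigma_2^2+a_3^2\sigma_3^2 .
\]
The round metric is $(a_1,a_2,a_3)=2(\sin s,\sin(\frac\pi3-s),\sin(\frac\pi3+s))$, with $0\le s\le\frac\pi3$. The metric $g$ is smooth at $s=0$ if the $a_i$ extend smoothly with $a_1$ odd, $\frac{da_1}{ds}(0)=2$, and $a_2(s)=a_3(-s)>0$; see \cite{VZ}. The antipodal map reflects the orbit space and exchanges $a_1$ with $a_2$.

\subsection{The Weyl tensor}
Put $n_i=a_i/(a_ja_l)$, $\mu_i=\frac12(n_j+n_l-n_i)$ and $L_i=\frac{d}{ds}\log a_i$. The orbits have Ricci eigenvalues $2\mu_j\mu_l$. By the Gauss and Codazzi equations, for a suitable orientation the eigenvalues of $W^\pm$ are
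\begin{equation}\label{weyl}
-\tfrac12\big(\tfrac{dL_i}{ds}+L_i^2+L_jL_l+2\mu_j\mu_l\big)^\circ\mp\big(n_iL_i-\mu_jL_l-\mu_lL_j\big),
\end{equation}
where ${}^\circ$ subtracts the mean over $i$.

By \emph{chart $i$} we mean the conformally invariant variables
\[
F=\frac{a_i^2}{a_ja_l},\qquad u=\log\frac{a_j}{a_l},\qquad dt=n_i\,ds .
\]
Then $g$ is conformal to $dt^2/F+F\sigma_i^2+e^u\sigma_j^2+e^{-u}\sigma_l^2$. A prime denotes $d/dt$, and we add a subscript when the chart needs to be named. We write $\tau$ for $t_1$. Set
\[
C=\cosh u,\quad S=\sinh u,\quad G=F-2C,\quad k=F'+2F-2C,\quad z=u'+2S/F .
\]
In terms of $A_i=L_i-\mu_i$,
\begin{equation}\label{charts}
k=a_i(2A_i-A_j-A_l),\qquad Fz=a_i(A_j-A_l).
\end{equation}
Substitution into \eqref{weyl} shows that, for the rescaled metric, the $i$-th eigenvalue of $W^+$ is $-X/6$ and the other two differ by $Y/2$, where
\begin{equation}\label{XY}
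X=k'+k-Fz^2,\qquad Y=Fz'-Gz .
\end{equation}
Reversing $t$ gives the corresponding quantities $\hat X,\hat Y$ for $W^-$. With $\Pi=Fu'^2+4S^2/F$ and $N=(4C-F)u'-2SF'/F$,
\begin{equation}\label{parts}
\begin{aligned}
\tfrac12(X+\hat X)&=F''+2F-2C-\Pi, & X-\hat X&=6G',\\
\tfrac12(Y+\hat Y)&=Fu''+4SC/F-2S, & Y-\hat Y&=2N .
\end{aligned}
\end{equation}
On an interval of orbits, define
\[
E^+=\int(X^2+3Y^2)\,dt,\qquad E^-=\int(\hat X^2+3\hat Y^2)\,dt,\qquad E=E^++E^- .
\]
Then $\int|W^\pm|^2=\frac{\pi^2}{12}E^\pm$. Differentiating and using \eqref{parts}, one finds
\begin{equation}\label{Psi}
X^2+3Y^2-\hat X^2-3\hat Y^2=12\Psi',\qquad
\Psi=\tfrac12G'^2+\tfrac12(4-G^2)u'^2+1+G\big(F-4S^2/F\big).
\end{equation}
The function $\Psi$ does not depend on the chart. In particular, $E\ge12|\Psi(t_2)-\Psi(t_1)|$ on $[t_1,t_2]$. We need one more lower bound, in the spirit of \cite{Gursky}.

\begin{lemma}\label{calib}
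In any chart, let $t_1<t_2$, $\xi=e^{t_1-t_2}$ and $\beta=1-\sqrt{E^+([t_1,t_2])/12}$. Then
\[
\xi(1-\xi)k(t_1)+\xi^2F(t_1)\le F(t_2)-\beta(1-\xi^2).
\]
If $F\to0$ at $t_2$ and $\beta>0$, then $-k\ge2\beta+2\sqrt{\beta F}$ at $t_1$.
\end{lemma}
\begin{proof}
For $\xi=e^{t-t_2}$, we have $[\xi(1-\xi)k+\xi^2F]'=\xi(1-\xi)(X+Fz^2)+2C\xi^2$. Now integrate, using $C\ge1$ and
\[
\int_{t}^{t_2}\xi^2(1-\xi)^2=\tfrac1{12}(1-\xi)^3(1+3\xi)\le\tfrac1{12}(1-\xi^2)^2 .
\]
The last claim follows from the arithmetic-geometric mean inequality.
\end{proof}

\subsection{The space of metrics}
In any chart, define
\[
h=\frac{2\sinh(u/2)}{\sqrt F},\quad\Gamma=1+\frac{Fh^2}4,\quad v=Fh'+\frac{F'h}2,\quad\zeta=v+2h,\quad\kappa=\frac{4-F'}{2F}.
\]
Then $u'=v/\sqrt{F\Gamma}$ and $\Pi=v^2/\Gamma+4\Gamma h^2$, and \eqref{XY} becomes
\begin{equation}\label{hform}
\begin{gathered}
X=F''+3F'+2F-2-Q,\qquad Q=v^2/\Gamma+6hv+(4\Gamma+F)h^2,\\
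Y=\sqrt{F/\Gamma}\,(\Yl+\Yc),\qquad \Yl=\zeta'+(\kappa-1)\zeta,\\
\Yc=-\frac{hv^2}{4\Gamma}+2h^2v+h^3\Big(2\Gamma+1-\frac{F'+F}2\Big).
\end{gathered}
\end{equation}
Also,
\begin{equation}\label{hprime}
(4\Gamma-F)\sqrt F\,h'=\sqrt\Gamma\,N+\tfrac12\sqrt F\,h\,G'.
\end{equation}

Let $\M$ be the set of triples $\gamma=(T,F,h)$ in chart 1 such that:
\begin{itemize}
\item $F\in H^2(0,T)$, $F(0)=0$, $F'(0)=4$, and $F>0$ on $(0,T]$;
\item $h$ satisfies \eqref{norm} on $(0,T)$;
\item $F=e^u$ and $F'=-3Fu'$ at $\tau=T$.
\end{itemize}
The last condition says that $u_3=0$ and $F_3'=0$. So $\gamma$ extends by reflection to a $C^1$ path across the whole orbit space, which we call its \emph{double}. The conditions at $T$ prescribe $h(T)$ and $h'(T)$ in terms of $F$. After rescaling $[0,T]$ and subtracting an affine function from $h$, the set $\M$ is open in a Hilbert space.

For smooth $\gamma$ we have $\Psi(0)=9$, so \eqref{Psi} gives
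\begin{equation}\label{J}
E(\gamma)=108+2\J(\gamma),\qquad \J:=E^+-6(1-F^{-2})^2\big|_T-\tfrac43(4-F^{-2})F'^2\big|_T .
\end{equation}
By density, this holds on $\M$. The double has $\mathcal W=\pi^2(18+\J/3)$.

To measure closeness to a cusp, fix a smooth non-increasing function $\Theta$ with $\Theta(F)=F^{-2}$ for $F\le\frac18$ and $\Theta(F)=0$ for $F\ge\frac14$. Put
\[
\N(\gamma)=\int\Theta(F_3)\,dt_3=\int_0^T\Theta\big(F^{-1/2}e^{-3u/2}\big)e^{-u}F^{-1}\,d\tau .
\]
Note that $d\N\neq0$ wherever $\N>0$. Call a subset of $\M$ \emph{tame} if it is bounded, and $T$ and $F/\tau$ have positive lower bounds on it.

\begin{lemma}\label{PS}
The functions $\J$ and $\N$ are smooth. If $(\gamma_n)$ is tame, $\lambda_n$ is bounded, and $d\J-\lambda_nd\N\to0$ along $\gamma_n$, then a subsequence converges in $\M$.
\end{lemma}
\begin{proof}
If $\tau$ is the squared radius, then \eqref{norm} is the $H^2$ norm of a radial function on a ball in $\mathbb R^4$. Thus $h^2\le K(1+|\log\tau|)$ and $\tau h'$ is bounded. The maps sending $h$ to $\sqrt\tau h,\tau^{3/2}h'\in C^0$ and to $h,\tau h'\in L^p$, $p<\infty$, are compact. Hardy's inequality gives $\kappa\in L^2$. So \eqref{hform} defines a smooth map $(X,Y)$ into $L^2$.

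Let $\gamma_n\rightharpoonup\gamma$, and let $(f,\phi)$ be the difference of the components $(F,h)$. Both $(X,Y)(\gamma_n)-(X,Y)(\gamma)$ and $d(X,Y)_{\gamma_n}(\gamma_n-\gamma)$ equal
\[
\Big(f'',\ \sqrt{F/\Gamma}\,\big[F\phi''+(2+\tfrac32F')\phi'+\tfrac12hf''\big]\Big)+o(1)\quad\text{in }L^2 .
\]
Testing the hypothesis on $\gamma_n-\gamma$ shows that this pair tends to zero. The operator $4\tau\phi''+8\phi'$ is the radial Laplacian on $\mathbb R^4$, so the convergence is strong.
\end{proof}

\subsection{The Bach equation}
Suppose that $d\J=\lambda\,d\N$ at $\gamma$. By symmetry, the double is a critical point of $\int(X^2+3Y^2-\lambda\Theta(F))\,dt$ in chart 3, so it is smooth on the principal part. Write $x=-X$ and $y=-3Y$, and let a dot denote $-d/dt$. With multipliers $p$ and $\varpi$ for the definitions of $k$ and $z$, the equations are
\begin{equation}\label{EL}
\begin{aligned}
\dot F&=2F-2C-k, & \dot x&=p-x,\\
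\dot k&=k-Fz^2+x, & \dot p&=-2p+z^2x+\frac{y^2}{3F}+\frac{2I}{F^2}-\frac\lambda2\Theta'(F),\\
\dot u&=2S/F-z, & \dot y&=2zx+(k/F-1)y+\varpi/F,\\
\dot z&=(2C/F-1)z+y/(3F),\quad & \dot\varpi&=2S(p-zy)-2C\varpi/F,
\end{aligned}
\end{equation}
where $q=Fzy$ and $I=S\varpi+Cq$. Reparametrisations of $t$ give the constraint
\begin{equation}\label{Ham}
\tfrac12x^2+\tfrac16y^2+x(k-Fz^2)-q-z\varpi+2I/F+p\dot F+\tfrac\lambda2\Theta=0 .
\end{equation}
By \eqref{Psi}, the time-reversed path satisfies the same system; we mark its variables with hats. The Bach tensor of an invariant metric is invariant, and is therefore an admissible variation after multiplication by a cutoff. Hence the metric is Bach-flat on any open interval where $\lambda\Theta=0$.

\section{Regularity}\label{Reg}
\begin{proof}[Proof of Theorem \ref{B}]
Regard $F,h,\zeta$ as independent, and impose $Fh'+(2+\frac12F')h=\zeta$ with a multiplier $\nu$. Put $V=\Yl+\Yc$ and $m=(\zeta-4h)/F=h'-\kappa h$. Below, a \emph{coefficient} is a smooth function of $(F,F',h,\zeta)$ with polynomial growth.

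The function $Q$ differs from $\zeta^2+2h\zeta-4h^2$ by $F$ times a coefficient. Hence $Q_h/F$ is $2m$ plus a coefficient. The Euler--Lagrange equations of $\frac12X^2+\frac32FV^2/\Gamma$ are
\begin{align}
3(FV/\Gamma)'&=3(FV/\Gamma)(\kappa-1+\partial_\zeta\Yc)-XQ_\zeta-\nu,\label{r1}\\
\nu'&=\kappa\nu-XQ_h/F+3V\partial_h\Yc/\Gamma-\tfrac34FhV^2/\Gamma^2,\label{r2}\\
X''&=\mathcal A'+\mathcal B .\label{r3}
\end{align}
Here $\mathcal A$ is a combination of $X,V,\nu$ with coefficients, and $\mathcal B$ is such a combination of $X,V,V\kappa,V^2,\nu m,\nu\kappa$. We also have
\begin{equation}\label{r4}
F\kappa=-\tfrac12\int_0^\tau F'',\qquad (Fm)'+(F'/F+2\kappa)Fm=\zeta'-4\kappa h .
\end{equation}

By hypothesis, $X,\kappa,\sqrt\tau V,\sqrt\tau m\in L^2$. Moreover $\kappa=O(\tau^{-1/2})$, and the coefficients are $O(\tau^{-\epsilon})$ for every $\epsilon>0$. Equation \eqref{r2} gives $\nu=O(\tau^{-1/2-\epsilon})$. Integrate \eqref{r1} from $0$; the constant of integration vanishes because $\sqrt\tau V\in L^2$. This gives $V=O(\tau^{-1/2-\epsilon})$. The same bound follows for $\zeta'$, and for $m$ by \eqref{r4}.

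Now \eqref{r3} shows that $X$ is continuous at $0$. In turn, so are $\zeta,h,F'',\kappa,\nu,V$ and $m$.

Suppose that $X,\nu,\zeta,h,\kappa,V,m$ and $F''$ are $C^r$ on $[0,\tau_0]$. The equations show that $X,\nu,\zeta,h$ and $FV/\Gamma$ are $C^{r+1}$, and hence so is $F''$. The operators $\phi\mapsto\tau^{-a}\int_0^\tau s^{a-1}\phi\,ds$, $a=1,2$, preserve $C^{r+1}$. By \eqref{r1} and \eqref{r4}, the functions $\kappa$, $V$ and $m$ are therefore $C^{r+1}$.

Thus $F$ and $h$ are smooth in $\tau$. It follows that $\tau$ is an even function of arc length, while $\sqrt F$ and $u$ are odd, and $\sqrt F$ has slope $2$. These are the smoothness conditions.
\end{proof}

\section{A Priori Bounds}\label{Bounds}
Let $\K=\{\gamma\in\M:\J(\gamma)\le-\frac1{50}\}$. The aim of this section is the following description of $\K$.

\begin{prop}\label{bounds}
There is a $\delta_1>0$ such that the following hold uniformly on $\K$.
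\begin{enumerate}
\item Let $\tau_0$ be the first time at which $F_1=\delta_1$. On $[0,\tau_0]$, the norms of $F$ and $h$ are bounded, and $F'$ has a positive lower bound.
\item On $[\tau_0,T]$, the functions $F_1,F_2$ have positive lower bounds. The $t_3$-length, the $H^2$ norm of $F_3$, and the functions $u_3$, $F_3u_3'$ are bounded.
\item Wherever $F_3\to0$, also $F_3',u_3,F_3u_3'\to0$.
\item $\N\to\infty$ if and only if $\min F_3\to0$, and in that case $\liminf\J\ge-6$.
\item Each set $\K\cap\{\N\le n\}$ is tame.
\end{enumerate}
\end{prop}

We work on the double, rescaled conformally so that $n_1+n_2+n_3=1$. Let $\varsigma\in\mathbb R$ be arc length, $\partial=d/d\varsigma$, $\ell=L^\circ$ and $H=2\sum n_i\ell_i$. In chart $i$,
\[
d\varsigma=\frac{F+2C}F\,dt,\qquad (n_i,\ 3\ell_i,\ \ell_j-\ell_l)=\frac{(F,\ F',\ Fu')}{F+2C}.
\]
We have $\partial n_i=n_i(2\ell_i-H)$. By \eqref{weyl}, the quantities
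\[
\mathbf E_i=(\partial\ell_i+2\ell_i^2+H\ell_i+2\theta\mu_j\mu_l)^\circ,\qquad\mathbf B_i=3n_i\ell_i-(n_j-n_l)(\ell_j-\ell_l),
\]
with $\theta=1$, satisfy
\begin{equation}\label{weighted}
\int\frac{|\mathbf E|^2+|\mathbf B|^2}{n_1n_2n_3}\,d\varsigma\le K .
\end{equation}
A \emph{valley solution} is a constant $(n,\ell)$ with $n_i=0$, $n_j=n_l$ and $\ell_j=\ell_l$.

\begin{lemma}\label{limits}
Let $(n,\ell)$ solve $\partial n_i=n_i(2\ell_i-H)$ and $\mathbf E=\mathbf B=0$ on $\mathbb R$, with $n$ in the closed simplex.
\begin{enumerate}
\item If $\theta=0$ and $\ell\not\equiv0$, it is a valley solution.
\item If $\theta=1$, it is a valley solution, or $n\equiv(\frac13,\frac13,\frac13)$, or the round metric up to permuting indices.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a point with $\ell\ne0$. If $n_i=0$, then $\mathbf B=0$ forces $n_j=n_l$ and $\ell_j=\ell_l$. Such data generate a valley solution.

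If $n$ is interior, then $\mathbf B=0$ gives $F'=2Su'$ and $(4-G^2)u'=0$. So $G=2$ nearby in the chart of the largest $a_i$. Then $\mathbf E=0$ and \eqref{parts} give $u'^2=\theta(4C+2)/(C+1)$. This is impossible for $\theta=0$, and is the round metric for $\theta=1$.

If $\ell\equiv0$ and $\theta=1$, then $(\mu_j\mu_l)^\circ=0$. So $n$ is the centre or the midpoint of an edge.
\end{proof}

\begin{lemma}\label{speed}
On $\K$, the function $|\ell|$ is uniformly bounded. In each chart, $u$ and $Fu'$ tend to zero wherever $F$ does.
\end{lemma}
\begin{proof}
Suppose that $\Lambda=\sup|\ell|\to\infty$. Centre at any point with $|\ell|\ge\Lambda/2$, multiply $\varsigma$ by $\Lambda$, and divide $\ell$ by $\Lambda$. By \eqref{weighted}, a subsequence converges locally uniformly to a solution with $\theta=0$, which is a valley solution. So at all such points, in one of the charts, $F$, $u$ and $Fu'/\Lambda$ tend to zero and $|F'|=(\sqrt{24}+o(1))|\ell|$.

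Start where $|\ell|$ is almost maximal, and move in the direction of increasing $F$ as long as $|\ell|\ge\Lambda/2$. This takes $t$-time $O(1/\Lambda)$, since $F\le1$. By \eqref{parts}, $F''\ge\frac12(X+\hat X)-2$, so $|F'|$ drops by at most $o(1)$. Thus $|\ell|$ never falls to $\Lambda/2$, and $F$ grows without bound. This is a contradiction.

Now centre, without rescaling, at points where $F\to0$. The weight in \eqref{weighted} tends to infinity, so every limit is a valley solution.
\end{proof}

\begin{lemma}\label{local}
There is a $\delta_0>0$ with the following property. If $F,|F'|\le\delta_0$ at a point of $\gamma\in\K$, in any chart, then $\Pi\le K\varepsilon$ at that point. Here $\varepsilon$ is the energy $E$ of the surrounding interval of unit length in the time $r=\int dt/F$.
\end{lemma}
\begin{proof}
By the preceding limit argument, $F,F',u,Fu'$ are $o(1)$ on this interval as $\delta_0\to0$. By \eqref{hprime}, $\int h_r^2\,dr\le K\varepsilon$. By \eqref{hform},
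\[
v=h_r+o(1)h,\qquad\sqrt{F\Gamma}\,Y=v_r+(4+o(1))v+(4+o(1))h ,
\]
and $\int FY^2\,dr\le\varepsilon$. Integrating the second identity against a bump function gives $\sup|h|\le K\sqrt\varepsilon+o(1)\sup|h|$. So $h$, and then $v$, are $O(\sqrt\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounds}]
Where $F,|F'|\le\delta_0$, Lemma \ref{local} and \eqref{parts} bound $F''$ in $L^2$. So $F'$ is uniformly H\"older continuous there. Since $F>0$, it follows that if $|F'|\le\delta_0/2$ and $F\to0$, then $F'\to0$.

For small $\delta_1$, each component of $\{F\le\delta_1\}$ on the double is therefore either \emph{slow}, with $|F'|<\delta_0/4$, or \emph{fast}, with $|F'|>\delta_0/2$. On a fast component $F$ is monotone. So the fast components are exactly the two that end at singular orbits. This proves (3).

On $[0,\tau_0]$, the slope $F'$ has positive upper and lower bounds. By \eqref{hprime}, $\int Fh'^2\le K$, so $h^2\le K(1+|\log\tau|)$. Since $\sqrt Fv=\sqrt\Gamma Fu'$ is bounded, so is $F^{3/2}h'$. Hence $\int(Fh')^4\le K$ and $Q$ is bounded in $L^2$. Now \eqref{hform} bounds first $F''$, and then $\tau^{3/2}h''$, in $L^2$. This proves (1).

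Suppose that $\min F\to0$ on a slow component. It then contains arbitrarily long $r$-intervals on which $F\to0$, and hence unit intervals with $\varepsilon\to0$. By Lemma \ref{local} and \eqref{Psi}, there are points on the first half with $F\to0$, $\ell\to0$ and $\Psi\to1$. The energy before such a point is at least $96-o(1)$, so $\liminf\J\ge-6$.

If this happens in chart 1 or 2, let $t_1$ be the point and $t_2$ its mirror image. By symmetry and \eqref{J}, $E^+([t_1,t_2])\le12-\frac1{25}+o(1)$. Use the chart in which $F(t_2)\to0$. In that chart $F(t_1)\to\infty$, and $k(t_1)>0$ by \eqref{charts}. This contradicts Lemma \ref{calib}. So $F_1$ and $F_2$ are bounded below on $[\tau_0,T]$.

Suppose that the $t_3$-length of $[\tau_0,T]$ is unbounded. Then there are arbitrarily long $t_3$-intervals in it whose energy tends to zero. If $F_3\to0$ on a unit interval, then (3) and \eqref{parts} show that its energy does not tend to zero. So we can centre at points where $F_3$ is bounded below, and apply Lemma \ref{limits}. The limit is not the round metric, since all components that it could enter are slow. So it is the centre, where $\Psi=0$. This gives $E\ge108-o(1)$, contrary to \eqref{J}.

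The rest of (2) follows from Lemmas \ref{speed} and \ref{local} and \eqref{parts}. Statement (4) now follows, since $F_3$ is uniformly Lipschitz. Finally, if $F_3$ is bounded below, then $n$ stays in a compact part of the open simplex on $[\tau_0,T]$. With (1), this gives (5).
\end{proof}

\section{A Path to the Cusp}\label{Path}
This section is carried out in chart 1. We write $w=e^\tau$, $\omega=e^T$ and
\[
F_0=\frac{(w-1)(w+3)}{w^2}.
\]
The pair $(F,h)=(F_0,0)$ is LeBrun's metric, and $F_0''+3F_0'+2F_0=2$. We will use the values
\begin{equation}\label{ints}
\int_1^{\omega}\frac{dw}{w(w+3)^4}\le0.00128,\quad0.002321,\quad0.00265\qquad\text{for }\omega=\tfrac32,\ 3,\ \infty .
\end{equation}

\begin{prop}\label{path}
There is a path in $\K$ which starts in $\{\J<-\frac{13}2\}$ and on which $\N$ is unbounded.
\end{prop}
The path is the union of those in Lemmas \ref{first} and \ref{second}.

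\subsection{An explicit family}
For $\frac43\le\omega\le3$, take $F=F_0$ and $h=w\Phi/(w+3)^2$, where
\[
\Phi=A-B(w^3+7w^2+7w-15).
\]
The conditions at $T$ read $h=1-1/F$ and $v=-F'(F+1)/(6F)$. They give
\[
A=\frac{(\omega+3)(10\omega^4+48\omega^3+53\omega^2-162\omega-45)}{3\omega^2(\omega-1)(3\omega^2+14\omega+7)},\qquad
B=\frac{(3-\omega)(8\omega^2-7\omega-3)}{3\omega^2(\omega-1)^2(3\omega^2+14\omega+7)} .
\]

\begin{lemma}\label{first}
This family lies in $\K$, and $\J<-\frac{13}2$ at $\omega=\frac43$. At $\omega=3$ it has $h=3w/(w+3)^2$.
\end{lemma}
\begin{proof}
Direct computation gives $X=-Q$, $\Yl=-12Bw^2$, and
\[
\zeta=\frac{\Lambda}{w+3},\qquad v=\frac{(3-w)\Phi}{(w+3)^2}-b,
\]
where
\[
\Lambda=A-B(4w^3+18w^2-22),\qquad b=B\,\frac{(w-1)(3w^2+14w+7)}{w+3}\le\tfrac14|\Yl| .
\]
Here $B\ge0$, so $\Phi$ and $\Lambda$ decrease from $A$ to
\[
\Phi(\omega)=\frac{(2\omega-3)(\omega+3)}{\omega(\omega-1)},\qquad\Lambda(\omega)=\frac{14\omega^3-22\omega^2-9\omega+9}{3\omega^2(\omega-1)} .
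\]
We have $A\le3.5$. Indeed, with $d=\omega-2$, this is the inequality
\[
39-77d+926.5d^2+889.5d^3+252.5d^4+21.5d^5\ge0 .
\]
Let $D=F_0'(T)=2(3-\omega)/\omega^2$, and put
\[
c_1=6(1-F_0(T)^{-2})^2,\qquad c_2=\tfrac43(4-F_0(T)^{-2}),\qquad c_3=\frac{(8\omega^2-7\omega-3)^2}{(\omega-1)^2(3\omega^2+14\omega+7)} .
\]
Then $\J=E^+-c_1-c_2D^2$ and $3\int F\Yl^2=c_3D^2$. Completing squares in $Q$ gives
\begin{equation}\label{Qbound}
-5h^2-\tfrac14Fh^2v^2\le Q\le\Big(1+\frac1{4-F}\Big)\zeta^2+Fh^4 .
\end{equation}
Note also that $F\le\frac43$ and $F'+F=1+3/w^2$. We estimate $E^+$ in three ranges.

\emph{The range $\omega\le1.5$.} Here $F\le1$, $|\Phi|\le3.5$, $|\Lambda|\le5.1$ and $b\le0.46$. So $|h|\le0.26$ and $|v|\le0.9$. Thus $|Q|\le35/(w+3)^2$ and $|\Yc|\le0.21$. Since $\int F\le0.239$ and $D\ge\frac43$,
\begin{equation}\label{R1}
E^+\le1.57+(\sqrt{c_3}+0.135)^2D^2 .
\end{equation}

\emph{The range $1.5\le\omega\le2.2$.} For all $\omega\ge1.5$ we have $\Phi\ge0$ and $\Lambda\ge-2$. So $0\le h\le\frac7{24}$, and $v$ decreases from at most $\frac7{16}$ to at least $-D/3$. Hence \eqref{Qbound} gives $-0.44\le Q\le\frac{11}8\zeta^2+0.0097$, and $\Yc\le0.135$.

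Where $v\ge0$, we have $v\le2h$ and so $\Yc\ge0$. Where $v<0$, we have $|v|\le b$, and
\[
\Yc\ge-\tfrac54hv^2\ge-\tfrac1{32}D|\Yl| .
\]
In the present range $B\ge0.0146$. So $\Yl\le-0.175$, and by concavity $\Lambda\le3.5-0.7(w-1)$. The latter gives $|Q|\le1.08/w$. Therefore
\begin{equation}\label{R2}
E^+\le0.59(1-\omega^{-2})+(1+D/32)^2c_3D^2 .
\end{equation}

\emph{The range $2.2\le\omega\le3$.} Now $|Q|\le17.2/(w+3)^2$ and $\int F\le\log3$. Allowing for the positive part of $\Yc$, we get
\begin{equation}\label{R3}
E^+\le0.75+(1+D/32)^2c_3D^2 .
\end{equation}

The functions $c_2$ and $c_3$ increase, $D$ decreases, and $c_1$ is monotone on each side of $1.5$. Between consecutive rows of the table below, insert the least favourable endpoint values into $\J=E^+-c_1-c_2D^2$, keeping $D^2$ as a common factor. With \eqref{R1}--\eqref{R3}, this gives the upper bound in the last column.
\[
\begin{array}{c|cccc|c}
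\omega&c_1&c_2&c_3&D&\J\text{ up to the next row}\\\hline
4/3&1.590&3.314&1.036&1.875&-2\\
1.4&0.346&3.680&1.596&1.633&-0.05\\
1.5&0&4&2.331&1.333&-0.5\\
1.6&0.117&4.186&2.954&1.094&-0.09\\
1.7&0.313&4.305&3.494&0.900&-0.14\\
1.75&0.409&4.348&3.739&0.816&-0.09\\
1.8&0.498&4.384&3.970&0.741&-0.07\\
1.85&0.579&4.414&4.189&0.672&-0.07\\
1.9&0.653&4.440&4.397&0.609&-0.09\\
1.95&0.719&4.462&4.597&0.552&-0.12\\
2&0.778&4.480&4.787&0.500&-0.11\\
2.1&0.876&4.509&5.146&0.408&-0.21\\
2.2&0.952&4.531&5.480&0.331&-0.04\\
2.3&1.011&4.547&5.793&0.265&-0.03\\
3&1.148&4.583&7.579&0&
\end{array}
\]
At $\omega=\frac43$ itself, \eqref{R1} gives $\J<-6.9$.
\end{proof}

\subsection{Rescaled self-dual metrics}
We next use the solutions of $X=Y=0$ that are smooth at $\tau=0$; compare \cite{Tod,Hitchin}. They are given by
\begin{equation}\label{SD}
\Xi'=C-\Xi,\qquad z=S/\Xi,\qquad k'=-k+Fz^2 .
\end{equation}
In the unknowns $U=(F/\tau,\Xi/\tau,k,h)$, this system has the form $\tau U'=\mathcal F(\tau,U)$ with $\mathcal F$ analytic. At $\tau=0$ and $U=(4,1,2,h_0)$, we have $\mathcal F=0$, and $d_U\mathcal F$ has eigenvalues $-1,-1,0,0$. None is a positive integer. So, by the Briot--Bouquet theorem, there is a unique analytic solution with these initial values, and it is analytic in $h_0$. Differentiation verifies that
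\begin{equation}\label{firstint}
k^2-F^2z^2=4w^{-2},\qquad CF-k\Xi=1-w^{-2}.
\end{equation}
In particular, $k\ge2/w$ and $F\ge F_0$.

Let $0\le h_0<1$, and suppose that $\Delta=F-2\Xi$ has a first positive zero $T$. Put $f=F(T)$. At $T$ we have $Fz=2S$, so \eqref{firstint} gives $(k-2C)(k+2C-2F)=0$ and $k<2C$. Hence, at $T$,
\begin{equation}\label{atT}
F'=h'=0,\qquad\Delta'=G=-\frac{1-\omega^{-2}}f<0,\qquad h^2=\frac{(f-1)^2-\omega^{-2}}{f^2}.
\end{equation}
For $h_0>0$, define $\lambda>1$ by $\lambda h(T)=1-1/f$. Then $\gamma_{h_0}=(T,F,\lambda h)$ lies in $\M$. For $h_0=0$ we have $\omega=3$, and $h/h_0\to16w/(w+3)^2$ as $h_0\to0$. So $\gamma_{h_0}$ extends continuously to $h_0=0$, where it equals the endpoint in Lemma \ref{first}.

\begin{lemma}\label{second}
Let $[0,h^*)\subset[0,1)$ be the maximal interval on which $T$ exists. On it, $\J(\gamma_{h_0})\le-0.4$ and $\N(\gamma_{h_0})$ is unbounded.
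\end{lemma}
\begin{proof}
On $(0,T)$, put $\vartheta=2\Xi/F\in(0,1)$. The functions $u$ and $\Xi$ increase, and
\[
v^2=\Gamma(1-\vartheta)^2Fz^2,\qquad hv=\tfrac12\vartheta(1-\vartheta)Fz^2,\qquad h^2=\vartheta^2Fz^2/(4\Gamma).
\]
Since $G'(0)=4(1-h_0^2)\ne0$, equation \eqref{Psi} gives $\Psi<9$ for $\tau>0$. But $\Psi\ge9$ wherever $G=2$. So $G<2$, which means $F<4\Gamma$.

It follows that $\Delta''+3\Delta'+2\Delta=Fz^2-2C\ge-2$. Thus $\Delta\ge(w-1)(3-w)/w^2$, and $\omega\ge3$. Also $f=2\Xi(T)\ge2(1-1/\omega)\ge\frac43$.

Next, $Fz\ge2S$ and $G<2$ give $(2C-k)'+(2C-k)\le2C-4S^2/F\le2$. Therefore
\[
-(\log Fz^2)'=\frac{2C-k}F\le\frac{2(1-1/w)}{F_0}=\frac{2w}{w+3}.
\]
Let $\Gamma_\lambda=1+\lambda^2Fh^2/4$, so that $\Gamma\le\Gamma_\lambda\le(f+1)^2/(4f)$. By \eqref{atT}, $(\lambda^2-1)h(T)^2=(\omega f)^{-2}$. Integrating back from $T$, we obtain
\begin{equation}\label{small}
(\lambda^2-1)Fz^2\le\frac{4(f+1)^2}{f^3(w+3)^2},\qquad\Gamma_\lambda-\Gamma\le\frac1{48}.
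\end{equation}
Since $X=Y=0$ for $(F,h)$, formula \eqref{hform} shows that for $\gamma_{h_0}$,
\begin{align*}
X&=-(\lambda^2-1)\Big[\frac{v^2}{\Gamma\Gamma_\lambda}+6hv+(4\Gamma+4\Gamma_\lambda-4+F)h^2\Big],\\
Y&=(\lambda^2-1)\,\lambda h\sqrt{\frac F{\Gamma_\lambda}}\,\Big[-\frac{v^2}{4\Gamma\Gamma_\lambda}+2hv+\Big(2\Gamma+2\Gamma_\lambda-1-\frac{F'+F}2\Big)h^2\Big].
\end{align*}
We have $\vartheta^2F\le f$. So the first bracket is at most
\[
\Big(\frac54+\frac{(f-1)^2}{4f}+\frac f4\Big)Fz^2=\frac{(2f+1)(f+1)}{4f}Fz^2 .
\]
For the second bracket, $F'+F=k-G>-2$, while \eqref{firstint} gives $\vartheta^2(F'+F)\le4C$. So its absolute value is at most $1.27Fz^2$. Finally, $\lambda h\sqrt{F/\Gamma_\lambda}\le2(f-1)/(f+1)$.

With \eqref{small} and $f\ge\frac43$, we conclude that
\[
|X|\le\frac{14.74}{(w+3)^2},\qquad|Y|\le\frac{3.92}{(w+3)^2}.
\]
By \eqref{ints}, $E^+\le0.7$. Hence $\J\le0.7-6(\frac7{16})^2<-0.4$.

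If $\N$ were bounded, the family would be tame by Proposition \ref{bounds}. Then $T$ and the solutions of \eqref{SD} would stay bounded, and $T$ would exist for $h_0=h^*$. For $h^*<1$, this contradicts maximality, because $\Delta'(T)<0$. For $h_0=1$, the solution is the round metric with $a_2$ and $a_3$ exchanged, for which $h\equiv1$. This contradicts \eqref{atT}.
\end{proof}

\section{Behaviour near a Cusp}\label{Cusp}
In this section we prove the following result. Unless stated otherwise, we use chart 3.

\begin{prop}\label{exit}
There is an $n_0$ such that no $\gamma\in\K$ with $\N(\gamma)\ge n_0$ satisfies $d\J=\lambda\,d\N$ with $\lambda\ge0$.
\end{prop}

We say that a solution of \eqref{EL} with $\lambda=0$ has a \emph{cusp of strength $\alpha$} at $t_c$ if it is defined just before $t_c$ and, as $\sigma=t_c-t\to0^+$,
\[
F\sim\sigma^2,\qquad x\to0,\qquad p\to\alpha,\qquad u,z,y,\varpi=O(\sigma^3).
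\]
The first lemma contains the sign conditions on which the proof rests.

\begin{lemma}\label{cone}
Suppose that a solution on $0<\sigma<\sigma_1$ has a cusp of strength $\alpha>0$. Assume that $k<0$, and that $F|z|\le2$ wherever $uz>0$. Then $e^\sigma x$ is positive and increasing.
\end{lemma}
\begin{proof}
As long as $I\ge0$, the system gives $\dot p\ge-2p$, so $p>0$ and $(e^\sigma x)^{\displaystyle\cdot}=e^\sigma p>0$. It is thus enough to prove $I\ge0$. Put
\[
P=Fp-q+\varpi,\qquad R=P+\max(1,e^u)Fp .
\]
From \eqref{EL},
\begin{align*}
\dot q&=2Fz^2x+z\varpi+\tfrac13y^2, &
\dot I&=2S^2p+Fz^2(2Cx-Sy)+\tfrac13Cy^2,\\
\dot P&=-kp-Fz^2x-z\varpi-2e^{-u}P/F, &
(Fp)^{\displaystyle\cdot}&=-(k+2C)p+Fz^2x+\tfrac13y^2+2I/F .
\end{align*}
Consider the two states
\begin{align*}
\text{(a)}&\quad u<0<z,\quad I>0,\quad2x+y>0,\quad\max(R,\varpi)>0;\\
\text{(b)}&\quad u>0,\ z>0,\quad y>0,\quad\varpi+q>0,\quad R>0 .
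\end{align*}
The system is unchanged when $(u,z,y,\varpi)$ changes sign, which gives mirror states (a$'$) and (b$'$). In state (b), we have $I=S(\varpi+q)+e^{-u}q\ge e^{-u}q>0$. We show that the solution cycles through these states as $\sigma$ increases.

\emph{State (a).} Here $2Cx-Sy>0$, so $I$ increases. If $2x+y=0$, then $q\le0$. So $R\ge0$, and
\[
F(2x+y)^{\displaystyle\cdot}=R-2kx>0 .
\]
If $R=0$ and $\varpi\le0$, then
\[
\dot R=-2kp+\tfrac13y^2-z\varpi+2I/F-2Sp>0 .
\]
If $\varpi=0$ and $R\le0$, then $q\ge2Fp$ and $\dot\varpi=2S(Fp-q)/F>0$. The function $u$ cannot return to zero, since there $I>0$ would give $\dot u=-z<0$.

So (a) can end only at $z=0$. At such a point, $I>0$ gives $\varpi<0$. Also $y\le0$, with $\dot y<0$ if $y=0$. Hence (b$'$) holds immediately afterwards.

\emph{State (b).} Here $z$ cannot reach zero, because $y>0$. If $y=0$, then $\dot y=2zx+\varpi/F>0$. If $\varpi+q=0$, then $R\ge0$ gives $SFp\ge(1-e^{-u})q$, and so
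\[
(\varpi+q)^{\displaystyle\cdot}=2Sp+2Fz^2x+\tfrac13y^2+(2e^{-u}/F-z)q\ \ge\ 2Fz^2x+(2-Fz)q/F>0 .
\]
If $R=0$, then
\[
\dot R=-(1+e^u)kp+(e^u-1)Fz^2x+\tfrac13e^uy^2+Fzp+(2e^uI/F-zq)>0,
\]
because $e^uI\ge q$ and $Fz\le2$. So (b) can end only at $u=0$, and (a) holds immediately afterwards. The zeros of $u$ are simple, so transitions do not accumulate.

\emph{The start.} For small $\sigma$, we have $|y|<2x$, $p>zy$, and $R>0$ for both mirror images. Thus $I$ increases from zero. Either $(u,z,y,\varpi)\equiv0$, and we are done, or $I>0$ for small $\sigma$.

If $uz<0$ at some small $\sigma$, the solution is in state (a) or (a$'$). Otherwise $u$ has no small zero, and we may assume $u>0$ and $z\ge0$. Since $\varpi$ and $y$ tend to zero with $\sigma$, their equations show in turn that $\varpi>0$ and $y>0$. Then $z>0$, and the solution is in state (b).
\end{proof}

\begin{lemma}\label{head}
Suppose that a solution starts smoothly at the singular orbit, ends at a cusp, and has $E^+<6$. Then the cusp has strength $\alpha\le0$.
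\end{lemma}
\begin{proof}
We check the hypotheses of Lemma \ref{cone}. By Lemma \ref{calib}, $-k\ge2\beta+2\sqrt{\beta F}$ with $\beta>0.292$. Since
\begin{equation}\label{Fz}
(Fz)'=(k/F-1)Fz+Y,
\end{equation}
we have $F|z|\le\|Y\|_{L^2}/\sqrt2\le1$ after the first zero of $z$. It remains to consider the interval before that zero.

Put $m_\pm=k_1\pm F_1z_1$ and $\varrho=Fe^{-u}=(a_3/a_1)^2$. By \eqref{charts},
\[
Fz=\tfrac12\sqrt\varrho\,m_-,\qquad-k=\sqrt\varrho\,\big(m_+-\tfrac12m_-\big).
\]
Both $m_\pm$ start at $2$. So on our interval $z>0$ and $0<m_-<2m_+$. In chart 1, we have $m_\pm'=(\pm z_1-1)m_\pm+X_1\pm Y_1$, and $z_1$ has the sign of $m_+-m_-$. Hence $m=\min(m_-,\sqrt{m_+m_-})$ satisfies
\[
\frac{dm}{d\tau}\le-m+\frac2{\sqrt3}\sqrt{X_1^2+3Y_1^2}.
\]
Therefore $m<2e^{-\tau}+2\sqrt{1-e^{-2\tau}}\le2\sqrt2$, and $m_-<4$.

On our interval, $u$ has at most one zero, and is negative before it. We claim that $F<2$ at such a zero. Let $E_1$ and $E_2$ be the values of $E^+$ before and after it. There $Fz^2=m_-^2/4<4$ and $F'=k+2-2F$. If $F\ge2$, then \eqref{Psi} gives
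\[
9+\frac{E_1}{12}\ge\Psi=(F-1)^2+\frac{F'^2}2+\frac{(4-F)Fz^2}2\ge1+\frac12\big(2+2\beta+2\sqrt{2\beta}\big)^2,
\]
where $\beta=1-\sqrt{E_2/12}$. The right side exceeds $10$ if $E_2\le5$, and exceeds $9.4$ if $E_1<1$. Both cases are impossible, which proves the claim.

Since $\varrho'=e^{-u}(k-Fz)-2\varrho+2<2-2\varrho$, we have $\varrho<2$ wherever $u\ge0$ on our interval. At such points $F\ge\varrho$, so
\[
m_+-\tfrac12m_-\ge\sqrt2\beta+2\sqrt\beta>\sqrt2 .
\]
If $m_+<m_-$, this would give $m>2\sqrt2$. So $m_-=m<2\sqrt2$, and $Fz<2$, as required.

If $\alpha>0$, Lemma \ref{cone} now gives $x\ge ce^t$ as $t\to-\infty$, with $c>0$. But $x$ is $6a_1a_2$ times an eigenvalue of $W^+$ of a smooth metric, and $t=\frac14\log\tau+O(1)$. So $x=O(\sqrt\tau)=O(e^{2t})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exit}]
Suppose that $\gamma_n\in\K$ satisfy $d\J=\lambda_nd\N$, with $\lambda_n\ge0$ and $\N\to\infty$. Work on the doubles, with the midpoint at $t=0$. By Proposition \ref{bounds}, a subsequence of the functions $F$ converges in $C^1_{\rm loc}$ to a non-negative limit with a non-empty compact zero set.

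\emph{Decay in the necks.} Fix a small $\delta$. Choose $\delta'$ so that $F,|F'|,|u|,|Fu'|\le\delta$ on $\{F\le2\delta'\}$. Put
\[
U=\big(u,\ Fz,\ Fy,\ F(\varpi-2Sx)\big).
\]
In the time $r=\int dt/F$, the system \eqref{EL} gives $U_r=(A_0+B)U$, where
\[
A_0=\begin{pmatrix}-2&1&0&0\\0&-2&-\frac13&0\\0&0&2&-1\\0&0&0&2\end{pmatrix},\qquad|B|\le K(\delta+F|x|).
\]
Since $\int(Fx)^2dr=\int Fx^2dt\le K\delta$, the matrix $B$ is small in $L^1$ on unit intervals. The first component of a solution of $U_r=A_0U$ determines the others, so the bound on $u$ implies a bound on $U$.

The exponential dichotomy of $A_0$ survives this perturbation \cite{Coppel}. Thus $|U|\le Ke^{-d}$, where $d$ is the $r$-distance to $\{F=\delta'\}$. As $F\ge\delta'e^{-\delta d}$, we obtain
\begin{equation}\label{decay}
|U|\le KF^{10}\quad\text{on }\{F\le\delta'\},\text{ uniformly in }n .
\end{equation}

\emph{The limit.} On this set,
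\[
\ddot x+3\dot x+2x=O\big(F^{10}(1+|x|)\big)+\tfrac12\lambda_n|\Theta'(F)| .
\]
Since $x$ is bounded in $L^2$, the last term is locally bounded in $L^1$. But $\int|\Theta'(F)|\to\infty$ near a zero of the limit, so $\lambda_n\to0$. Hence the convergence is smooth where the limit $F$ is positive, and there \eqref{EL} and \eqref{Ham} hold with $\lambda=0$. By Proposition \ref{bounds}(1) and Theorem \ref{B}, the limit is smooth at the singular orbit.

Near the zeros of $F$, the limit $x$ is Lipschitz, and $x'$ has bounded variation with only upward jumps. By \eqref{hform} and \eqref{decay}, $F$ is $C^2$, and $F''=2-x$ at its zeros. At an endpoint of a component of $\{F>0\}$, the constraint \eqref{Ham} gives $\frac12x^2-2x=0$. As $F''\ge0$, this forces $x=0$ and $F''=2$. So every such endpoint is an isolated zero, and is a cusp in both time directions.

Let $t_c\le0$ be the first zero, and let $\alpha$ and $\hat\alpha$ be its strengths from the left and from the right. Since $\hat x=x+6G'$,
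\begin{equation}\label{jump}
\alpha+\hat\alpha=-x'(t_c^-)+x'(t_c^+)+12\ge12 .
\end{equation}

\emph{The contradiction.} At a cusp, $\Psi=1$. So before $t_c$ we have $E=2E^++96$. Since $E<108$ on the first half, $E^+<6$ before $t_c$, and $E<12$ on $(t_c,0)$.

Lemma \ref{head} gives $\alpha\le0$, so $\hat\alpha>0$ by \eqref{jump}. By symmetry, $t_c\neq0$. Thus there is a next zero $t_c'\le-t_c$, and $E^-<12$ on $(t_c,t_c')$.

Reverse time on this interval. Lemma \ref{calib} gives $\hat k<0$. Integrating \eqref{Fz} from $t_c'$ gives $F|\hat z|\le\|\hat Y\|_{L^2}/\sqrt2<2$. By Lemma \ref{cone}, $e^{t-t_c}\hat x$ is positive and increasing. This is impossible, because $\hat x\to0$ at $t_c'$.
\end{proof}

\section{Existence}\label{Final}
We finish with a mountain pass argument in a region with boundary, of the kind used in \cite{Schechter}.

\begin{proof}[Proof of Theorem \ref{A}]
Fix $\epsilon\in(0,\frac12)$. Choose $n\ge n_0$ larger than the value of $\N$ at the start of the path in Proposition \ref{path}. By Proposition \ref{bounds}, we may also assume that $\J>-6-\epsilon$ on $\K\cap\{\N=n\}$. Suppose that $\J$ has no critical point in the tame set
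\[
\mathcal R=\K\cap\{\J\ge-6-\epsilon\}\cap\{\N\le n\}.
\]

By Lemma \ref{PS}, $\|d\J\|$ is bounded below on $\mathcal R$. On $\mathcal R\cap\{\N=n\}$, the norm $\|d\N\|$ is bounded below as well, since $d\N$ converges along weakly convergent tame sequences. By Lemma \ref{PS} and Proposition \ref{exit}, $\|d\J-\lambda\,d\N\|$ is then bounded below there, uniformly in $\lambda\ge0$.

A partition of unity now gives a bounded, locally Lipschitz vector field $Z$ near $\mathcal R$, and a $c>0$, such that
\[
d\J(Z)\le-c\ \text{ on }\mathcal R,\qquad d\N(Z)>0\ \text{ on }\mathcal R\cap\{\N=n\}.
\]
Under the flow of $Z$, each point of $\K\cap\{\N\le n\}$ reaches, in finite time, one of the disjoint sets $\{\J\le-6-\epsilon\}$ and $\{\N=n\}$. The flow is transverse to their boundaries, so both outcomes are open conditions. Follow the path of Proposition \ref{path} until it first meets $\{\N=n\}$. Its two endpoints have different outcomes, which contradicts connectedness.

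So for every $\epsilon$ there is a critical point in $\K$ with $\J\ge-6-\epsilon$. These points have $\N<n_0$ by Proposition \ref{exit}. By Lemma \ref{PS}, they subconverge to a critical point with $-6\le\J\le-\frac1{50}$. Its double is Bach-flat and smooth on the principal part. By Theorem \ref{B}, an invariant metric $g$ in its conformal class is smooth on $\Sp^4$. By \eqref{J}, $16\pi^2\le\mathcal W(g)<18\pi^2$.

Since $\Sp^4$ has signature zero, $\int|W^+|^2=\int|W^-|^2>0$. So $g$ is neither conformally flat nor half conformally flat.

Finally, the Gauss--Bonnet formula gives $\mathcal W+\frac1{24}\int\mathrm{scal}^2=16\pi^2$ for an Einstein metric on $\Sp^4$. An Einstein metric conformal to $g$ would therefore be Ricci-flat. A scalar-flat metric is unique up to scale in its conformal class, so this metric would be $\SO(3)$-invariant. By Bochner's theorem its Killing fields would be parallel, which is impossible on $\Sp^4$.
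\end{proof}

\end{document}
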